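\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{question}{Question}
\newtheorem{OldTheorem}{Theorem}
\renewcommand{\theOldTheorem}{\Alph{OldTheorem}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\title{On the sharpness of the Jessen--Marcinkiewicz--Zygmund theorem for rare bases of rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Two theorems of 1935 settle how much integrability is needed to differentiate an integral with respect to all rectangles. Let $\mathcal R^n$ be the family of rectangles $\prod_{i=1}^n[a_i,b_i)$, and let $f_R$ be the average of $f$ over $R$. A family $\B\subset\mathcal R^n$ \emph{differentiates} a class of functions if, for each $f$ in the class and almost every $x$, we have $f_R\to f(x)$ as $\diam R\to0$ with $x\in R\in\B$. We write $f\in\Psi(L)$ if $f$ and $\Psi(|f|)$ are locally integrable, and put
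\[
\Phi_\alpha(t)=t(1+\log^+t)^\alpha,\qquad L(\log L)^\alpha=\Phi_\alpha(L),\qquad \alpha\ge0.
\]

\begin{OldTheorem}[Jessen--Marcinkiewicz--Zygmund, \cite{JMZ}]\label{A}
The family $\mathcal R^n$ differentiates $L(\log L)^{n-1}$.
\end{OldTheorem}

\begin{OldTheorem}[Saks, \cite{Saks}]\label{B}
If $\Psi(t)=o(t\log^{n-1}t)$ as $t\to\infty$, then $\mathcal R^n$ does not differentiate $\Psi(L)$.
\end{OldTheorem}

A smaller family of rectangles may differentiate more functions. In this paper a \emph{basis} is a nonempty translation invariant family $\B\subset\mathcal R^n$. It is a \emph{differentiation basis} if $\B_\delta=\{R\in\B:\diam R<\delta\}$ is nonempty for every $\delta>0$. We say that $\B$ is of \emph{weak type} $L(\log L)^\alpha$ if the operator $M_\B f(x)=\sup_{x\in R\in\B}|f|_R$ satisfies
\begin{equation}\label{weak}
|\{M_\B f>\lambda\}|\le C\int_{\R^n}\Phi_\alpha(|f|/\lambda),\qquad\lambda>0.
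\end{equation}
The \emph{depth} of a rectangle with sides $r_1,\dots,r_n$ is the vector $d(R)\in\Z^n$ with $d_i(R)=\lfloor\log_2(1/r_i)\rfloor$. The \emph{spectrum} of $\B$ is the set of depths of its rectangles. An \emph{antichain} is a subset of $\R^n$ in which no two distinct points are comparable coordinatewise. In the plane the spectrum decides whether Theorem~\ref{B} survives.

\begin{OldTheorem}[Stokolos, \cite{Sto1}]\label{C}
Let $\B$ be a differentiation basis in $\R^2$. If the spectrum of every $\B_\delta$ contains arbitrarily large antichains, then Theorem~\ref{B} holds for $\B$. Otherwise $\B$ differentiates $L^1$.
\end{OldTheorem}

For $n\ge3$ there are results in both directions. Stokolos \cite{Sto2} extended Theorem~\ref{B} to rectangles whose sides are taken from an arbitrarily rare dyadic sequence. Such bases are compared with the full dyadic basis in Safaryan's thesis \cite{Saf}. Further sufficient conditions for the sharpness of the exponent $n-1$ are due to D'Aniello--Moonens \cite{DM}, Hagelstein--Stokolos \cite{HS}, Hagelstein--Oniani--Stokolos \cite{HOS} and Gauvan \cite{Gau}. On the other hand, a logarithm is saved when one side is a monotone function of the others (C\'ordoba \cite{Cor}, Rey \cite{Rey}, Martikainen \cite{Mar}), and for monomial and other structured families (see \cite{Mar,SCFZ,CFSZ}).

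For an arbitrary basis, Martikainen \cite{Mar} proved that the $L^p$ norm of $M_\B$ grows like an integer power of $1/(p-1)$. This power does not determine the weak type. For instance, it equals $2$ both for the sides $(s,t,st)$ and for the sides $(s,t,1/(st))$, whose sharp weak types are $L\log L$ and $L(\log L)^2$. He also found a basis with sharp weak type $L\log L\log\log L$, disproving the conjecture of Hagelstein and Stokolos that only integer powers of the logarithm occur. To our knowledge, the following question has remained open in every dimension $n\ge3$.

\begin{question}
For which bases is the class $L(\log L)^{n-1}$ optimal? If it is not optimal for a given basis, how much can be gained?
\end{question}

We show that the answer depends on a single pattern. From now on $n\ge3$, and
\[
\Delta_q=\{a\in\Z^n:\ a_i\ge0,\ a_1+\dots+a_n=q\}.
\]

\begin{definition}\label{def}
A set $D\subset\R^n$ contains a simplex of order $q$ if there are numbers $c_{i,0}<c_{i,1}<\dots<c_{i,q+1}$, $1\le i\le n$, such that $D$ meets the cell
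\[
\prod_{i=1}^n[c_{i,a_i},c_{i,a_i+1})
\]
for every $a\in\Delta_q$. A basis contains a simplex of order $q$ if its spectrum does.
\end{definition}

The spacing of the numbers $c_{i,j}$ is arbitrary. For $D\subset\Z^n$ they may be rounded up to integers, and we always do so. In the plane such a simplex would be an antichain of $q+1$ points. The main result says that omitting one simplex saves a \emph{power} of the logarithm.

\begin{theorem}\label{T1}
If a basis contains no simplex of order $q\ge2$, then it is of weak type $L(\log L)^{n-1-\varepsilon}$, where
\[
\varepsilon=\frac{c_n}{q^{n-1}\log^nq}.
\]
The constant in \eqref{weak} depends only on $n$ and $q$.
\end{theorem}

\begin{theorem}\label{T2}
If a basis $\B$ contains simplices of all orders, then for every large $t$ there is a set $E$ with $0<|E|<\infty$ and
\[
|\{M_\B\I_E>1/t\}|\ge c_n\,t\log^{n-1}t\cdot|E|.
\]
\end{theorem}

These estimates give the higher dimensional form of Theorem~\ref{C}.

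\begin{theorem}\label{T3}
For a differentiation basis $\B$ the following conditions are equivalent.
\begin{itemize}
\item[(i)] For every $\delta>0$ the basis $\B_\delta$ contains simplices of all orders.
\item[(ii)] If $\Psi:[0,\infty)\to[0,\infty)$, $\Psi(0)=0$ and $\liminf_{t\to\infty}\Psi(t)/(t\log^{n-1}t)=0$, then there is a nonnegative $\Z^n$-periodic function $f\in\Psi(L)$ such that
\[
\limsup_{\diam R\to0,\ x\in R\in\B}f_R=\infty\qquad\text{for every }x\in\R^n.
\]
\item[(iii)] There is no $\alpha<n-1$ for which $\B$ differentiates $L(\log L)^\alpha$.
\end{itemize}
\end{theorem}

In particular, no basis has an optimal class such as $L(\log L)^{n-1}/\log\log L$, in contrast with Martikainen's example just above $L\log L$. The gain in Theorem~\ref{T1} is sharp apart from the factor $\log^nq$.

\begin{theorem}\label{T4}
For every large $q$ there is a basis that contains no simplex of order $q$ and is not of weak type $L(\log L)^\alpha$ for any $\alpha<n-1-C_nq^{1-n}$.
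\end{theorem}

The proof of Theorem~\ref{T1} has two parts. Lemma~\ref{count} reduces the maximal inequality to counting antichains. Counting principles of this kind are due to Martikainen \cite{Mar}, and we claim no priority for that reduction. We include a short proof to keep the paper self-contained. The new step is Lemma~\ref{anti}, which finds a simplex in every antichain of almost maximal size. It is a forbidden pattern theorem in the spirit of Marcus and Tardos \cite{MT}, but its proof uses the familiar pigeonhole argument of quantitative differentiation. The test sets of Lemma~\ref{test} go back to Stokolos \cite{Sto1,Sto2}, and the passage to divergence at every point follows \cite{SCFZ}. Section~\ref{app} gives applications to rectangles of constant volume and to Fatou's theorem in the polydisc.

\section{Some definitions and auxiliary lemmas}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$. We put $\one=(1,\dots,1)$ and $\|x\|=\max_i|x_i|$. Distances and balls refer to this norm. The strong maximal operator $M=M_{\mathcal R^n}$ is bounded on $L^2$, so
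\begin{equation}\label{taub}
|\{M\I_U\ge\eta\}|\le C\eta^{-2}|U|.
\end{equation}

The first lemma is the selection of C\'ordoba and Fefferman \cite{CF}, applied twice.

\begin{lemma}\label{sel}
Let $0<\eta<1$. Every finite family $\mathcal F$ of rectangles has a subfamily $\mathcal G$ such that $|\bigcup\mathcal F|\le C\eta^{-4}|\bigcup\mathcal G|$ and, for each $R\in\mathcal G$, the other members of $\mathcal G$ cover a part of $R$ of measure at most $2\eta|R|$.
\end{lemma}

\begin{proof}
Go through $\mathcal F$ in some order. Keep a rectangle if those already kept cover at most the fraction $\eta$ of it. If $U$ is the union of the rectangles kept, then $\bigcup\mathcal F\subset\{M\I_U\ge\eta\}$, and \eqref{taub} applies. Repeat the procedure with the kept rectangles in the reverse order.
\end{proof}

Let $I_j(t)$ be the dyadic interval of length $2^{-j}$ containing $t$, and let $P_u(x)=\prod_iI_{u_i}(x_i)$. For a set $V$, let $V^i(x)\subset\R$ be its section by the line through $x$ parallel to the $i$th axis. We call a function, a set or a measure \emph{simple} if the function, the indicator or the density is constant on the dyadic cubes of some generation. The total mass of a measure $\mu$ is denoted by $|\mu|$. The next lemma holds for all $n\ge1$.

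\begin{lemma}\label{marg}
Let $\mu,\nu$ be simple measures on $[0,1)^n$, let $U\subset[0,1)^n$ be a simple set, and let $u$ be a simple map into $\{0,1,\dots\}^n$ with $P_{u(x)}(x)\subset U$ for $\nu$-almost all $x$. Suppose that for every $i$ and every simple set $V\subset[0,1)^n$,
\begin{equation}\label{H}
\nu\{x:\ I_{u_i(x)}(x_i)\subset V^i(x)\}\le K\int|V^i(x)|\,d\mu(x).
\end{equation}
Then $|\nu|\le C_nK|U|^{1/n}|\mu|$.
\end{lemma}

\begin{proof}
For $n=1$ take $V=U$. Let $n>1$ and $|U|>0$. Write $x=(t,y)$ with $y=(x_2,\dots,x_n)$, and let $\nu_y$ be the measure in $t$ whose density is that of $\nu$ at $(t,y)$. For $i\ge2$ let $v_i(y)$ be the least integer $v\ge0$ with $\nu_y\{u_i>v\}\le|\nu_y|/n$. Then
\begin{equation}\label{quant}
\nu_y\{u_i\le v_i(y)\text{ for all }i\ge2\}\ge\frac{|\nu_y|}n,\qquad
\nu_y\{u_i\ge v_i(y)\}\ge\frac{|\nu_y|}n\quad(i\ge2).
\end{equation}
Put $\eta=|U|^{1/n}$, $U_y=\{t:(t,y)\in U\}$ and $U'=\{y:|U_y|>\eta\}$, so that $|U'|\le\eta^{n-1}$. Call $y$ good if $P_{v(y)}(y)\subset U'$, and bad otherwise.

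For each bad $y$ choose $y'\in P_{v(y)}(y)\setminus U'$ and put $V_y=U_{y'}$. For good $y$ put $V_y=\varnothing$. The choices can be made so that these are the sections of a simple set $V$. Suppose that $y$ is bad, $P_{u(x)}(x)\subset U$, and $u_i(x)\le v_i(y)$ for all $i\ge2$. Then $I_{u_1(x)}(t)\times P_{v(y)}(y)\subset U$, so $I_{u_1(x)}(t)\subset V_y$. Since $|V_y|\le\eta$, the first inequality in \eqref{quant} and \eqref{H} with $i=1$ give
\[
\nu\{x:\ y\text{ is bad}\}\le nK\eta|\mu|.
\]

Let $\mu'$ be the $y$-marginal of $\mu$, and let $\nu'$ be the $y$-marginal of $\nu$ restricted to good $y$. If $u_i(x)\ge v_i(y)$, then $I_{u_i(x)}(x_i)\subset I_{v_i(y)}(x_i)$. Hence the second inequality in \eqref{quant}, together with \eqref{H} for sets of the form $[0,1)\times V'$, shows that $\mu',\nu',v$ satisfy \eqref{H} with the constant $nK$. By induction,
\[
|\nu'|\le C_{n-1}nK|U'|^{1/(n-1)}|\mu|\le nC_{n-1}K\eta|\mu|.
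\]
Adding the two bounds finishes the proof.
\end{proof}

For $D\subset\Z^n$ let $N_D(m)$ be the largest size of an antichain contained in a set $\pi(D)$, where $\pi(d)=(\pi_1(d_1),\dots,\pi_n(d_n))$ and each $\pi_i:\Z\to\{1,\dots,m\}$ is nondecreasing.

\begin{lemma}\label{count}
Let $0\le\alpha\le n$, and suppose that $N_D(m)\le Km^\alpha$ for all $m\ge1$. If $f\ge0$, then the union of all dyadic rectangles $R$ with $d(R)\in D$ and $f_R>1$ has measure at most $CK\int\Phi_\alpha(f)$.
\end{lemma}

\begin{proof}
It suffices to treat a finite family of such rectangles. Since $\Phi_\alpha$ is convex, we may replace $f$ by its averages over small dyadic cubes and assume that $f$ is simple. Take the subfamily $\mathcal G$ from Lemma~\ref{sel}, with $\eta=\eta(n)$ to be fixed below.

Let $E^i_jf(x)$ be the average of $f$ over $I_j(x_i)$ in the $i$th variable. Define
\[
g_i(x,j)=\min_{l\ge j}E^i_lf(x),\qquad
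\pi_i^x(j)=1+\big\lfloor\log_2^+\big(4n\,g_i(x,j)\big)\big\rfloor.
\]
Since $g_i(x,j)\le f(x)$, the function $\pi^x_i$ is nondecreasing with values between $1$ and $m(x)=1+\lfloor\log_2^+(4nf(x))\rfloor$. Call a point $x\in R\in\mathcal G$ \emph{regular for} $R$ if
\begin{itemize}
\item[(a)] $g_i(x,d_i(R))\ge1/(4n)$ for all $i$;
\item[(b)] no other $R'\in\mathcal G$ containing $x$ satisfies $\pi^x(d(R'))\le\pi^x(d(R))$.
\end{itemize}
We show that the regular points carry at least half of $\int_Rf$.

Fix $i$. On each segment of $R$ parallel to the $i$th axis, the points where the $i$th inequality in (a) fails form a disjoint union of dyadic intervals with averages below $1/(4n)$. So the integral of $f$ over the set where (a) fails is at most $|R|/4\le\frac14\int_Rf$.

Let $G\subset R$ be the set where (a) holds and (b) fails, and let $U$ be the part of $R$ covered by the other members of $\mathcal G$. If $x\in G$ and $R'$ violates (b), then $g_i(x,d_i(R\cap R'))\le2g_i(x,d_i(R))$ for all $i$. Hence there is a depth $u(x)\ge d(R\cap R')$, which we take to be a simple function of $x$, with
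\[
P_{u(x)}(x)\subset U,\qquad E^i_{u_i(x)}f(x)\le2E^i_{d_i(R)}f(x),\quad 1\le i\le n.
\]
Rescale $R$ to $[0,1)^n$ and put $d\mu=f\,dx$, $d\nu=f\I_G\,dx$. Consider a unit segment in direction $i$ on which $f$ has average $w$. The points of $G$ on it with $I_{u_i(x)}(x_i)\subset V^i(x)$ are covered by disjoint dyadic subintervals of $V^i(x)$ with averages at most $2w$. The integral of $f$ over these points is therefore at most $2w|V^i(x)|$. Integration over all such segments gives \eqref{H} with the constant $2$. By Lemma~\ref{marg},
\[
\int_Gf\le2C_n(2\eta)^{1/n}\int_Rf\le\frac14\int_Rf
\]
for a suitable $\eta$.

Thus the integral of $f$ over the points regular for $R$ is at least $|R|/2$. By (b), the rectangles for which a given $x$ is regular have distinct and pairwise incomparable vectors $\pi^x(d(R))$. There are at most $N_D(m(x))$ of them. Consequently
\[
\sum_{R\in\mathcal G}|R|\le2\int f(x)N_D(m(x))\,dx\le CK\int\Phi_\alpha(f).\qedhere
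\]
\end{proof}

An antichain in $\{1,\dots,m\}^n$ has at most $m^{n-1}$ points, since it meets each axis-parallel line at most once. The following lemma is the main step of the paper.

\begin{lemma}\label{anti}
For every $q\ge2$ there is an integer $T$ with $n\le T\le Cq^{n-1}\log^nq$ such that every antichain $A\subset\{1,\dots,m\}^n$ with $\#A>2^Tm^{n-1-1/T}$ contains a simplex of order $q$.
\end{lemma}

\begin{proof}
Let $b=2^s$, $s\ge1$, be the least power of two with $b/s\ge C_2q$. Put $J=\lceil C_1b^{n-1}\rceil$ and $T=Js$. The large constants $C_1,C_2$ depend only on $n$ and are chosen below. Since $b\le Cq\log q$, the number $T$ has the stated size.

\emph{Step 1: an extremal box.} Put $\theta=(n-1-1/T)/n$. Among all products $Q$ of integer intervals choose one that maximizes $\#(A\cap Q)/(\#Q)^\theta$. The maximum exceeds $2^T$. Let $l$ and $L$ be the numbers of points in the shortest and the longest side of $Q$. As $\#(A\cap Q)\le\#Q/L$ and $\#Q\le lL^{n-1}$, we have
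\[
2^T<\frac{(\#Q)^{1-\theta}}L\le l^{(1+1/T)/n}L^{((n-1)/T-1)/n}\le l.
\]
Map each side of $Q$, say with $L_i$ points, increasingly onto $\{1/L_i,2/L_i,\dots,1\}$. Let $Z\subset(0,1]^n$ be the image of $A\cap Q$, and let $\mu$ be the uniform probability measure on $Z$. It is enough to find the simplex in $Z$.

A box $P$ with sides at least $2^{-T}$ contains at most $2^n|P|\,\#Q$ points of the rescaled grid. By maximality $\mu(P)\le(2^n|P|)^\theta$. Since $|P|^{-1/(nT)}\le2$, this gives
\begin{equation}\label{frost}
\mu(P)\le2^{n+1}|P|^{(n-1)/n}\qquad\text{if all sides of }P\text{ are at least }2^{-T}.
\end{equation}

\emph{Step 2: a Lipschitz graph and a good cube.} Put $y(x)=(x_1-x_n,\dots,x_{n-1}-x_n)$. For $x,x'\in Z$ the coordinates of $x-x'$ are neither all positive nor all negative. Hence $|x_n-x_n'|\le\|y(x)-y(x')\|$. So $x_n=h(y(x))$ on $Z$ for a $1$-Lipschitz function $h$, which we extend to $\R^{n-1}$ with the same constant. Then $\sum_j|\partial_jh|\le1$ almost everywhere, and $Z$ lies in the image of the $2$-Lipschitz map
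\[
\Gamma(y)=(y,0)+h(y)\one.
\]

For a dyadic cube $I\subset[-1,1)^{n-1}$ of side at least $2^{-T}$ define
\[
\rho_I=\frac{\mu(\Gamma(I))}{|I|},\qquad F_I=\big(\rho_I,(\nabla h)_I\big).
\]
By \eqref{frost}, $\rho_I\le4^n$. Let $F_t$ be the function equal to $F_I$ on each cube $I$ of side $2^{-t}$. Then $F_0,\dots,F_T$ is a vector valued martingale bounded by $C$. Its increments are orthogonal, so for some $t\in\{0,s,\dots,(J-1)s\}$,
\[
\int|F_{t+s}-F_t|^2\le C/J.
\]
The cubes of side $\ell=2^{-t}$ with $\rho_I\ge2^{-n}$ carry at least half of the mass, so their total volume is at least $4^{-n}/2$. Therefore one of these cubes, which we call $I$, satisfies
\begin{equation}\label{energy}
\sum_{I'}|F_{I'}-F_I|^2\le\frac{Cb^{n-1}}J<4^{-n},
\end{equation}
provided $C_1$ is large. Here and below $I'$ runs over the $b^{n-1}$ dyadic subcubes of $I$ of side $\lambda=\ell/b$. In particular $\rho_{I'}>0$, so every $I'$ meets $y(Z)$.

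\emph{Step 3: the graph is flat over $I$.} Put $g=(\nabla h)_I$ and $\varphi(y)=h(y)-g\cdot y$. The function $\varphi$ is $2$-Lipschitz, and $\sum_{I'}|(\nabla\varphi)_{I'}|^2\le1$ by \eqref{energy}. Let $y,y'\in I$ differ only in the $j$th coordinate. The cubes $I'$ that meet the segment $[y,y']$ form a row. The averages of $\varphi$ over the two end faces of this row differ by $\lambda\sum(\partial_j\varphi)_{I'}$, the sum being taken over the row. Hence
\[
|\varphi(y)-\varphi(y')|\le4\lambda+\lambda\sum_{I'\text{ in the row}}|(\nabla\varphi)_{I'}|.
\]
Let $K\subset I$ be a dyadic cube of side $p\lambda$, $p\ge1$. Join two independent random points of $K$ by $n-1$ axis-parallel segments, changing one coordinate at a time. Each segment lies in a uniformly distributed row of $K$. By the Cauchy--Schwarz inequality, the mean of the sum over such a row is at most $p\cdot p^{-(n-1)/2}$, and this is at most $1$ because $n\ge3$. Thus the mean oscillation of $\varphi$ on $K$ is at most $C\lambda$. It follows that the averages of $\varphi$ over $K$ and over any child of $K$ differ by at most $C\lambda$. Summing over $s$ generations, we get
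\[
|\varphi(y)-\varphi_I|\le Cs\lambda,\qquad y\in I.
\]

Let $\Pi$ be the hyperplane parametrized by $(y,0)+(g\cdot y+\varphi_I)\one$, and let $x^0\in\Pi$ correspond to the centre of $I$. There is a number $\kappa=Cs\ell/b$ with the following two properties.
\begin{itemize}
\item[(P1)] Every point of $\Gamma(I)$ is within distance $\kappa$ of $\Pi$.
\item[(P2)] Every $x\in\Pi$ with $\|x-x^0\|<\ell/4$ is within distance $\kappa$ of $Z$.
\end{itemize}
Indeed, in (P2) we have $y(x)\in I$, and the cube $I'$ containing $y(x)$ meets $y(Z)$. The equation of $\Pi$ is $w\cdot(x-x^0)=0$, where
\[
w=\Big(-g_1,\dots,-g_{n-1},\,1+\sum_jg_j\Big),\qquad\sum_iw_i=1,\qquad\|w\|\le2.
\]

\emph{Step 4: the normal is positive and nondegenerate.} Let $k>n$ be an integer, to be fixed in terms of $n$. Once $k$ is fixed, we take $C_2$ so large that
\begin{equation}\label{kappa}
b\ge k,\qquad\kappa<\frac{\ell}{20kq}.
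\end{equation}
Suppose that $|w_i|\le1/k$ for some $i$. The points $x\in\Gamma(I)$ satisfy $\|x-x^0\|\le3\ell$, and by (P1)
\[
\Big|\sum_{j\ne i}w_j(x_j-x^0_j)\Big|\le C\ell/k.
\]
Some $w_j$ with $j\ne i$ is at least $1/n$. Hence $\Gamma(I)$ is covered by $Ck^{n-2}$ boxes with side $6\ell$ in direction $i$ and side $\ell/k\ge2^{-T}$ in the other directions. By \eqref{frost},
\[
2^{-n}\ell^{n-1}\le\mu(\Gamma(I))\le Ck^{n-2}\big(\ell^nk^{1-n}\big)^{(n-1)/n}=Ck^{-1/n}\ell^{n-1}.
\]
The constant here does not depend on $k$ or $C_2$. We fix $k$ so that this inequality is false. Then $|w_i|>1/k$ for all $i$.

Suppose that $w_i<0$, and let $e_i$ be the $i$th unit vector. The vector $v=\one+e_i/|w_i|$ is parallel to $\Pi$, and its coordinates lie in $[1,2k]$. Apply (P2) to $x^0$ and $x^0+\ell v/(10k)$. By \eqref{kappa} we obtain two points of $Z$, one larger than the other in every coordinate, which is impossible. Thus $1/k<w_i\le2$ for all $i$.

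\emph{Step 5: the simplex.} Put $\sigma=\ell/(5kq)$ and
\[
c_{i,j}=x^0_i+\frac{\sigma}{w_i}\Big(j-\frac qn-\frac12\Big),\qquad0\le j\le q+1.
\]
For $a\in\Delta_q$ the centre of the corresponding cell lies on $\Pi$, at distance at most $\sigma kq=\ell/5$ from $x^0$. The half-sides of the cell are at least $\sigma/4>\kappa$. By (P2) the cell meets $Z$.
\end{proof}

The next lemma provides the test sets.

\begin{lemma}\label{test}
If $\B$ contains a simplex of order $m\ge1$, then there are a dyadic cube $Q$ and sets $E,\Omega\subset Q$ with
\[
|E|=2^{-nm}|Q|,\qquad|\Omega|\ge c\,m^{n-1}2^{-m}|Q|,
\]
such that each $x\in\Omega$ lies in some $R\in\B$ with $|R\cap E|\ge2^{-n-(n-1)m}|R|$. If $\B=\B_1$, one may take $Q=[0,1)^n$.
\end{lemma}

\begin{proof}
For $a\in\Delta_m$ let $d(a)$ be a point of the spectrum in the corresponding cell. Take a dyadic cube $Q$ of depth at most $d(a)$ for all $a$. If $\B=\B_1$, the unit cube will do. The binary digit of $t$ in position $l\in\Z$ is $\lfloor2^lt\rfloor\bmod2$. Mark the digits of $x_i$ in the positions $c_{i,j}+1$, $1\le j\le m$. These $nm$ digits are independent and equidistributed on $Q$. Let $E$ be the subset of $Q$ on which they all vanish.

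A dyadic rectangle of depth $d(a)+\one$ fixes exactly the first $a_i$ marked digits of each $x_i$. Let $\Omega_a\subset Q$ be the set where these $m$ digits vanish. It is a union of such rectangles $P$, and $|P\cap E|=2^{-(n-1)m}|P|$ for each of them. Every such $P$ lies in some $R\in\B$ with $|R|\le2^n|P|$.

Put $\Omega=\bigcup_a\Omega_a$. Consider the part of $\Omega_a$ where, for each $i$ with $a_i<m$, the next marked digit of $x_i$ equals $1$. These parts are pairwise disjoint, and each has measure at least $2^{-m-n}|Q|$. Finally, $\#\Delta_m\ge m^{n-1}/(n-1)!$.
\end{proof}

Let $H=\{z\in\R^n:\ z_1+\dots+z_n=0\}$. The last lemma shows that a simplex lying in $H$ is almost evenly spaced near its centre.

\begin{lemma}\label{rigid}
Let $q\ge q_0(n)$, and let $\Sigma\subset H$ contain a simplex of order $q$ with integers $c_{i,j}$. Then there are a number $g\ge1$ and a ball in $H$ of radius $cqg$, every point of which is within distance $ng$ of $\Sigma$.
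\end{lemma}

\begin{proof}
Put $F(a)=\sum_ic_{i,a_i}$. For $a\in\Delta_q$ the corresponding cell meets $H$, so $F(a)\le0<F(a+\one)$. By monotonicity,
\begin{equation}\label{F}
F(a)\le0\ \text{ if }\sum a_i\le q,\qquad F(a)>0\ \text{ if }\sum a_i\ge q+n\text{ and }a\ge\one.
\end{equation}
Let $i\ne j$, $1\le u,v\le2q/5$ and $1\le p\le n+1$. Since $n\ge3$ and $q$ is large, there is $a\in\Delta_q$ with $a\ge\one$, $a_i=u$ and $a_j=v+p$. Replace these two entries by $u+p+n$ and $v$. Comparing the two values of $F$ by \eqref{F}, we get
\begin{equation}\label{pex}
c_{j,v+p}-c_{j,v}<c_{i,u+p+n}-c_{i,u}.
\end{equation}
Let $g$ be the largest of the gaps $c_{j,v+1}-c_{j,v}$ with $1\le j\le n$ and $1\le v\le2q/5$. Applying \eqref{pex} with $p=1$, and then with $p=n+1$ to return to the same coordinate, we find
\[
c_{i,u+2n+1}-c_{i,u}>g\qquad\text{for all }i\text{ and }1\le u\le2q/5.
\]

Take $a^0\in\Delta_q$ with $|a_i^0-q/n|\le1$ for all $i$, and a point $z^0\in\Sigma$ in its cell. If $c$ is small, every $z\in H$ with $\|z-z^0\|\le cqg$ lies in a cell whose index $a$ satisfies $\|a-a^0\|\le q/(20n)$. All indices within $n$ of the $a_i$ then belong to $[1,2q/5]$. Since $F(a)\le0<F(a+\one)$, relation \eqref{F} gives $|\sum a_i-q|<n$. Changing $a_1$ by less than $n$, we reach an element of $\Delta_q$. Its cell contains a point of $\Sigma$ within distance $ng$ of $z$.
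\end{proof}

\section{Bases without large simplices}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $D$ be the spectrum of the basis $\B$, and let $\pi$ be as in the definition of $N_D(m)$. If $\pi(D)$ contained a simplex of order $q$, then so would $D$, because the preimages under $\pi_i$ of the intervals $[c_{i,j},c_{i,j+1})$ are consecutive nonempty intervals of $\Z$. Hence Lemma~\ref{anti} gives
\[
N_D(m)\le2^Tm^\alpha,\qquad\alpha=n-1-\varepsilon,
\]
once $c_n$ is so small that $\varepsilon\le1/T$.

Let $f\ge0$, and let $U$ be the union of the dyadic rectangles $P$ with $d(P)\in D$ and $f_P>1$. By Lemma~\ref{count}, $|U|\le C2^T\int\Phi_\alpha(f)$. Suppose that $R\in\B$ and $f_R>4^n$. The rectangle $R$ meets at most $2^n$ dyadic rectangles of depth $d(R)$, each of volume less than $2^n|R|$. One of them, say $P$, therefore has $f_P>1$, and $R$ lies in the concentric triple of $P$. Thus
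\[
\{M_\B f>4^n\}\subset\{M\I_U\ge3^{-n}\}.
\]
Now \eqref{taub}, applied with $4^n|f|/\lambda$ in place of $f$, proves \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $p=2^s$, $s\ge1$. Let $Y$ be the set of vectors $y\in\Z^{n-1}$ with nonnegative entries for which there is no $j\ge0$ such that the coefficients of $2^j,\dots,2^{j+s-1}$ equal $1$ in the binary expansions of all the entries. Put
\[
\Sigma=\Big\{\Big(y,-\sum_iy_i\Big):\ y\in Y\Big\}\subset H.
\]
Let $\B$ consist of all translates of the rectangles $R_z=\prod_i[0,2^{-z_i})$, $z\in\Sigma$. Its spectrum is $\Sigma$.

Every cube in $\R^{n-1}$ of side $2p2^j$, $j\ge0$, contains a cube $\prod_i[k_i2^j,(k_i+1)2^j)$ with all $k_i\equiv-1\pmod p$, and this smaller cube misses $Y$. Suppose that $\Sigma$ contains a simplex of order $q\ge q_0$. By Lemma~\ref{rigid} there is a cube in $\R^{n-1}$ of side $cqg$, every point of which is within $ng$ of $Y$. Taking $2ng<2^j\le4ng$, we get a contradiction as soon as $q\ge C_3p$, where $C_3$ depends only on $n$. Given a large $q$, we let $p$ be the largest power of two with $C_3p\le q$. Then $\B$ contains no simplex of order $q$.

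Let $m=2^N$, and let $y$ be uniformly distributed in $\{0,\dots,m-1\}^{n-1}$. The condition $y\in Y$ is an intersection of at most $N$ decreasing events in the independent binary digits of $y$, each of probability at least $1-p^{1-n}$. By Harris's inequality \cite{Har}, the probability of an intersection of decreasing events is at least the product of their probabilities. Therefore the number of these $y$ that belong to $Y$ is at least
\[
m^{n-1}(1-p^{1-n})^N\ge m^\gamma,\qquad\gamma=n-1-2p^{1-n}.
\]
The corresponding rectangles $R_z$ have volume $1$ and contain $E=[0,2^{-m})^n$. Their corners $\prod_i[2^{-z_i-1},2^{-z_i})$ are pairwise disjoint. Hence
\[
|\{M_\B\I_E>2^{-nm-1}\}|\ge2^{-n}m^\gamma.
\]
Inequality \eqref{weak} would bound the left side by a constant times $m^\alpha$. Letting $m\to\infty$ gives $\alpha\ge\gamma\ge n-1-Cq^{1-n}$.
\end{proof}

\section{Bases with large simplices}

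\begin{proof}[Proof of Theorem~\ref{T2}]
Let $m$ be the largest integer with $2^{n+(n-1)m}<t$, and apply Lemma~\ref{test}. Then $M_\B\I_E>1/t$ on $\Omega$, and
\[
|\Omega|\ge c\,m^{n-1}2^{(n-1)m}|E|\ge c\,t\log^{n-1}t\cdot|E|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
(i)$\Rightarrow$(ii). All sets in this part are $\Z^n$-periodic, and their measures are taken in one period. Fix $k\ge1$, and choose $a\ge1$ with $2e^{-a}(k+\Psi(k))\le2^{-k}$. For a large number $t$, let $m$ be the largest integer with $k2^{n+(n-1)m}\le t$. Apply Lemma~\ref{test} to $\B_{1/k}$ and extend $E$ and $\Omega$ periodically.

Take $J=\lceil a/|\Omega|\rceil$ independent random translates of $\Omega$. The expected measure of the uncovered set is $(1-|\Omega|)^J\le e^{-a}$. So for some choice of the translations the uncovered set lies in an open set $O_k$ with $|O_k|\le2e^{-a}$. Let $E_k$ be the union of the same translates of $E$. Then
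\[
|E_k|\le(a+1)\frac{|E|}{|\Omega|}\le\frac{C(n,k,a)}{t\log^{n-1}t}.
\]
By the assumption on $\Psi$, we can choose $t=t_k$ so that $(t_k+\Psi(t_k))|E_k|\le2^{-k}$. Define
\[
f=\sup_k\max\big(t_k\I_{E_k},\,k\I_{O_k}\big).
\]
Almost every point belongs to only finitely many of the sets $E_k,O_k$, so the supremum is attained almost everywhere. We put $f=0$ on the remaining null set. The integral of $f+\Psi(f)$ over a period is at most $2\sum_k2^{-k}$.

Let $x\in\R^n$ and $k\ge1$. If $x$ lies in one of the chosen translates of $\Omega$, then $x\in R$ for some $R\in\B_{1/k}$ with $f_R\ge t_k2^{-n-(n-1)m}\ge k$. Otherwise $x\in O_k$, and $f_R\ge k$ for every sufficiently small $R\in\B$ containing $x$. This proves (ii).

(ii)$\Rightarrow$(iii). Take $\Psi=\Phi_\alpha$.

(iii)$\Rightarrow$(i). If (i) fails, then by Theorem~\ref{T1} some $\B_\delta$ is of weak type $L(\log L)^\alpha$ with $\alpha<n-1$. Let $f\in L(\log L)^\alpha$. As differentiation is local, we may assume that $f$ has compact support. For $\lambda>0$ and continuous $g$, the set where $\limsup|f_R-f(x)|>2\lambda$ is contained in
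\[
\{M_{\B_\delta}(f-g)>\lambda\}\cup\{|f-g|>\lambda\}.
\]
The measure of this union is at most a constant times $\int\Phi_\alpha(|f-g|/\lambda)$, which can be made arbitrarily small. Hence $\B$ differentiates $L(\log L)^\alpha$.
\end{proof}

\section{Applications}\label{app}

For rectangles of constant volume the criterion becomes metric. Let $\Sigma\subset H$ be nonempty, and let $\B(\Sigma)$ be the basis of rectangles with sides $2^{-z_1},\dots,2^{-z_n}$, $z\in\Sigma$.

\begin{corollary}\label{vol}
The basis $\B(\Sigma)$ fails to be of weak type $L(\log L)^\alpha$ for all $\alpha<n-1$ if and only if, for every $\eta>0$, there is a ball in $H$ of some radius $\rho\ge1/\eta$, every point of which is within $\eta\rho$ of $\Sigma$.
\end{corollary}

\begin{proof}
By Theorems~\ref{T1} and~\ref{T2}, the first property means that $\B(\Sigma)$ contains simplices of all orders. Equivalently, $\Sigma$ contains simplices of all orders with integers $c_{i,j}$. Lemma~\ref{rigid} then supplies the balls.

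Conversely, take such a ball for $\eta=1/(8q)$, with centre $z^0$. Put $\sigma=\rho/(2q)\ge4$ and $c_{i,j}=\lceil z^0_i+\sigma(j-q/n-1/2)\rceil$. For $a\in\Delta_q$ the point $z^0+\sigma(a-\frac qn\one)$ belongs to the ball, so it is within $\sigma/4$ of a point of $\Sigma$. That point lies in the cell with index $a$.
\end{proof}

Gauvan \cite{Gau} considered the case where $z_1,\dots,z_{n-1}$ range over a set $A\subset\Z$. He proved that the exponent $n-1$ is sharp if $A$ contains arbitrarily long arithmetic progressions. By Corollary~\ref{vol}, the exact condition is that for every $\eta>0$ the set $A$ is $\eta\rho$-dense in some interval of length $\rho\ge1/\eta$. For example, the squares satisfy it and the powers of two do not.

The same alternative governs Fatou's theorem in the polydisc. Let $\Lambda\subset(0,1/2)^n$ have $0$ as a limit point, and let $\B$ be the basis of rectangles whose side vectors belong to $\Lambda$. For a $\Z^n$-periodic function $f$, let $u(r,x)$ be its Poisson integral with radii $1-r_1,\dots,1-r_n$.

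\begin{corollary}
If $\B$ does not satisfy condition (i) of Theorem~\ref{T3}, then there is $\alpha<n-1$ such that, for every periodic $f\in L(\log L)^\alpha$, every $\kappa>0$ and almost every $x$,
\[
u(r,y)\to f(x)\qquad\text{as }r\to0,\quad r\in\Lambda,\quad|y_i-x_i|\le\kappa r_i.
\]
If $\B$ satisfies (i), then for every $\Psi$ as in (ii) there is a periodic $f\in\Psi(L)$ with $\limsup_{r\to0,\,r\in\Lambda}u(r,x)=\infty$ for all $x$.
\end{corollary}

\begin{proof}
For $|t|\le1/2$, the Poisson kernel on $\R/\Z$ with radius $1-r_i$ is comparable to $r_i/(r_i^2+t^2)$. If $f\ge0$ and $R\ni x$ has side vector $r$, this gives $u(r,x)\ge cf_R$. So the second statement follows from Theorem~\ref{T3}.

Suppose that $\B_\delta$ contains no simplex of order $q\ge2$, and take $\alpha=n-1-\varepsilon$ from Theorem~\ref{T1}. For $k\in\{0,1,\dots\}^n$ put $|k|=\sum k_i$. Let $M_k$ be the maximal operator of the basis obtained from $\B_\delta$ by multiplying the $i$th side by $2^{k_i+1}$. Its spectrum is a translate of that of $\B_\delta$, so \eqref{weak} holds for $M_k$ uniformly in $k$. Let $\tilde f=f\I_{[-1,2)^n}$. For $x\in[0,1)^n$, small $r\in\Lambda$ and $|y_i-x_i|\le\kappa r_i$, the kernel estimate gives
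\[
|u(r,y)|\le C(n,\kappa)\sum_k2^{-|k|}M_k\tilde f(x).
\]
The right side is at most $C'(n,\kappa)\lambda$ outside the sets $\{M_k\tilde f>2^{|k|/2}\lambda\}$. Their total measure is at most a constant times $\sum_k2^{-|k|/2}\int\Phi_\alpha(|\tilde f|/\lambda)$. Approximation by continuous functions, as in the proof of Theorem~\ref{T3}, completes the argument.
\end{proof}

\section*{Conclusion}

For translation invariant bases of rectangles in $\R^n$, $n\ge3$, we have obtained the following.
\begin{itemize}
\item[1.] Saks' theorem holds for a differentiation basis exactly when its arbitrarily small rectangles contain simplices of all orders. In that case the divergence occurs at every point.
\item[2.] Every other differentiation basis differentiates $L(\log L)^\alpha$ for some $\alpha<n-1$.
\item[3.] The gain in the weak type exponent guaranteed by omitting the simplex of order $q$ is $q^{1-n}$, up to a factor $\log^nq$.
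\end{itemize}
We do not know whether the factor $\log^nq$ can be removed. The exact optimal class of an individual basis that omits a simplex is not determined here.

\end{document}
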